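\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[ruled]{algorithm2e}
\usepackage[colorlinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{definition}{Definition}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\title{Can an Interior Point Method Solve Conic Programs\\ at the Cost of One Factorization?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Linear programs, and semidefinite programs with one block and a full set of constraints, can be solved in about the time it takes to factorize one normal matrix. We prove that the same holds for products of semidefinite cones of arbitrary and unequal sizes, together with any cones of constant dimension. A deterministic interior point method (IPM) solves every such program with $N$ scalar variables in $N^{9/4+o(1)}\log(1/\varepsilon)$ arithmetic operations, the best known bound for one dense linear system. No nondegeneracy is assumed. The method weights each barrier by the order of its block and delays the primal scaling matrix one eigenvector at a time. As a result, the number of passes over the data depends on the order of the largest block, and only logarithmically on the number of blocks. A randomized version gives a corresponding bound for programs with few constraints.
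\end{abstract}

\section{Introduction}

We study the pair of conic programs
\[
\text{(P)}\quad \min_x\ \ip{c}{x}\ \ \text{s.t.}\ \ Ax=b,\ x\in\K,
\qquad\quad
\text{(D)}\quad \max_{y,s}\ \ip{b}{y}\ \ \text{s.t.}\ \ A^\top y+s=c,\ s\in\K^*,
\]
where $A\in\mathbb{R}^{m\times N}$ and $\K=\K_1\times\dots\times\K_B$. Each block $\K_i$ is either the cone of positive semidefinite matrices of order $n_i$, or a cone of constant dimension, for which we set $n_i=1$. Let $n:=\max_i n_i$. At the price of a constant factor in $N$, this format covers linear programs (LP), convex quadratic programs, second-order cone programs \cite{btn}, semidefinite programs (SDP), and exponential and power cones.

The main cost of an IPM is the factorization of its normal matrices, each of which takes $N^{\omega+o(1)}$ operations on dense data. Gao, Liu, Ye and Udell \cite{glyu} observed that the primal scaling matrix is stable enough for a factorization to be reused, and that part of the scaling can be delayed. Their guarantee concerns the late iterations on a nondegenerate LP. Their largest measured speedups are on SDPs, for which they give no complexity bound.

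In the worst case, the whole IPM is known to cost about one factorization at two extremes: when all blocks have constant size \cite{cls,lsz}, and when there is a single block \cite{hjstz}. The two arguments are different. The first updates only a few coordinates in a typical iteration. The second has just $N^{1/4}$ iterations per bit, and so can afford a dense matrix-vector product in each. A model with one large matrix variable and many linear inequalities enjoys neither advantage, and nor does a model with many blocks of intermediate size. This leaves a basic question:

\begin{center}
\textit{Can every conic program of this form be solved in the time of a few factorizations?}
\end{center}

With the current bounds for matrix multiplication, the answer is yes.

\paragraph{Contributions.}
\begin{itemize}[leftmargin=12pt]
\item We prove a stability theorem for the primal scaling matrix that is uniform in the block sizes. On a weighted central path, $\tau$ iterations require a correction of rank only $\Ot(\tau^2)$, as in LP. Forming all corrections and right-hand sides needed to halve the gap costs $\Ot(\sqrt n)$ passes over the data (\textbf{Theorem \ref{thm:stable}}).
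\item We obtain a deterministic $N^{9/4+o(1)}\log(1/\varepsilon)$ algorithm for all block structures (\textbf{Theorem \ref{thm:square}}). A smaller exponent would give a faster algorithm for dense linear systems.
\item For $m\ll N$, we obtain an algorithm with expected cost $\Ot(N\sqrt n\,(m+n)+\sqrt N m^2+Nm^{5/4+o(1)})$ per bit of accuracy (\textbf{Theorem \ref{thm:tall}}).
\end{itemize}

The table puts the second result in context for $m=\Theta(N)$. Its middle column is the cost of just one dense matrix-vector product in each of the $(\sum_i n_i)^{1/2}$ iterations of the standard method.

\begin{center}
\begin{tabular}{lccc}
\toprule
Cone & One product per iteration & Earlier $N^{9/4}$ bound & Here\\
\midrule
Blocks of constant size & $N^{5/2}$ & \cite{cls,lsz} & $N^{9/4}$\\
One block & $N^{9/4}$ & \cite{hjstz} & $N^{9/4}$\\
$\sqrt N$ blocks of order $N^{1/4}$ & $N^{19/8}$ & none known to us & $N^{9/4}$\\
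Order $\sqrt N$, plus $N$ inequalities & $N^{5/2}$ & none known to us & $N^{9/4}$\\
\bottomrule
\end{tabular}
\end{center}

\subsection{Related Work}

\paragraph{IPM in matrix multiplication time.}
Cohen, Lee and Song \cite{cls} reached the current matrix multiplication time for LP. Their result was derandomized in \cite{brand} and refined in \cite{jswz}, and a recent preprint \cite{truly} attains $N^{\omega+o(1)}$ for every value of $\omega$. Lee, Song and Zhang \cite{lsz} treat convex blocks of constant dimension. We use their exponential potential for blockwise centrality errors. Weighted barriers appear in this framework in work on small treewidth \cite{dly,gs}. We also use the dyadic update schedule described in \cite{lv}, the buffered Woodbury updates of \cite{cls,brand}, and the detection of large changes by sketching from \cite{blss,dly}.

\paragraph{Arithmetic complexity of SDP.}
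For one block of order $n$, Jiang et al.\ \cite{jklps} introduced low-rank updates of an approximate slack matrix and obtained $\Ot(\sqrt n(mn^2+m^\omega+n^\omega))$. Huang et al.\ \cite{hjstz} obtained $\Ot(\sqrt n(m^2+n^4)+m^\omega+n^{2\omega})$ by turning these into low-rank updates of the Hessian. We use both ideas. Song and Zhang \cite{sza,szb} improve the bounds when $m$ is well below $n^2$. All these bounds are stated in terms of the total order of the matrix, which for (P) is $\sum_i n_i$.

\paragraph{Scaled barriers.}
Our weight $n_i$ is, up to a constant factor, the one carried by the universal barrier of the semidefinite cone \cite{guler}. In the sampling literature it is known to make the Hessian stable in Frobenius norm \cite{llv,kv}. Our contribution is to combine this weight with two granularities of delay, eigenvectors for the scaling matrix and whole blocks for the right-hand side, and to bound the cost of both for every block structure.

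\subsection{Notations}

We write $x_i,s_i,c_i,A_i$ for the parts belonging to block $i$, and $X_i$ when $x_i$ is viewed as a matrix. For positive definite operators, $P\approx_t Q$ means $e^{-t}Q\preceq P\preceq e^tQ$. Let $\|z\|_P:=\ip{z}{Pz}^{1/2}$ and $\|z\|_P^*:=\|z\|_{P^{-1}}$. For a vector indexed by blocks, $\|z\|_w:=(\sum_i n_iz_i^2)^{1/2}$, so that $|z_i|\le\|z\|_w$. The symbol $\Ot$ hides powers of $\log N$.

Let $\omega(t)$ be the exponent of multiplying an $N\times N^t$ matrix by an $N^t\times N$ matrix, and $\omega=\omega(1)$. This exponent is convex in $t$ and unchanged when the three dimensions are permuted \cite{lr}. Inversion has exponent at most $\omega$ \cite{bh}. The best bounds are $\omega\le 9/4$ \cite{openai} and $\omega(1/2)=2$ \cite{uzn}. We count exact real operations, including square roots, exponentials and Gaussian samples. An eigendecomposition of order $k$ is charged $O(k^3)$.

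\section{Interior Point Method and Weighted Scaling Matrix}\label{sec:ipm}

This section defines the central path and shows that a primal scaling step tolerates outdated information in every block.

\subsection{Cones and Barriers}

A semidefinite block has the barrier $\phi_i=-\log\det$, the parameter $\nu_i=n_i$, and the interior point $e_i=I$. Every other block is a proper cone of constant dimension. It comes with an interior point $e_i$ and a logarithmically homogeneous self-concordant barrier $\phi_i$ of constant parameter $\nu_i\geq1$, whose gradient and Hessian take constant time. Put
\[
H_i:=\nabla^2\phi_i(x_i),\qquad g:=(-n_i\nabla\phi_i(e_i))_i,\qquad \nu:=\textstyle\sum_i n_i\nu_i=\Theta(N).
\]
We assume $N\ge2$ and the following.
\begin{enumerate}[leftmargin=35pt,label=\textbf{A\arabic*:},ref=\textbf{A\arabic*}]
\item $A$ has full row rank.\label{A1}
\item (P) has an optimal solution $x^\star$. We know positive numbers $R\ge\ip{g}{x^\star}$ and $\bar c\ge\max_i\|c_i\|^*_{\nabla^2\phi_i(e_i)}$.\label{A2}
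\end{enumerate}
For semidefinite blocks these are bounds on a weighted trace of $x^\star$ and on the Frobenius norms of $c$. For $\varepsilon\in(0,1/2]$, we call $x\in\K$ an \emph{$\varepsilon$-solution} if
\[
\ip{c}{x}\le\ip{c}{x^\star}+\varepsilon\bar cR
\qquad\text{and}\qquad
\|Ax-b\|\le\varepsilon\|b-RAe\|.
\]

\subsection{Weighted Central Path}

We follow the central path of $\sum_i n_i\phi_i$. A rank-one change of $X_i$ changes the Hessian on a subspace of dimension $n_i$, and the weight $n_i$ makes the path pay for it accordingly. The barrier parameter $\nu$ remains $O(N)$. Fix the constants
\[
\eta:=\tfrac1{100},\qquad \Lambda:=16N^2,\qquad \lambda:=\tfrac{\ln\Lambda}{\eta}\ge400,\qquad
\alpha:=\tfrac{\eta}{\lambda},\qquad \delta:=\tfrac{\eta\alpha}{\sqrt\nu}.
\]

\begin{definition}[Proximity to the path]
For $x\in\operatorname{int}\K$ and $\mu>0$, let
\[
\psi_i:=\frac{s_i}{\mu n_i}+\nabla\phi_i(x_i),\qquad \gamma_i:=\|\psi_i\|^*_{H_i},\qquad \Phi:=\sum_i n_ie^{\lambda\gamma_i}.
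\]
We call $(x,y,s,\mu)$ \emph{centered} if $Ax=b$, $A^\top y+s=c$ and $\Phi\le\Lambda$. In particular, a centered point has $\gamma_i\le\eta$ for every $i$.
\end{definition}

\begin{lem}[Initialization and termination]\label{lem:init}
Under \ref{A1} and \ref{A2}, adding two scalar blocks and one constraint gives a program with an explicit centered point. Any centered point of that program whose $\mu$ is smaller by a suitable factor $O(N^2/\varepsilon^2)$ yields an $\varepsilon$-solution of (P).
\end{lem}

From now on all notation refers to this enlarged program.

\subsection{Primal Step with Delayed Data}

\begin{definition}[Delayed data]
A triple $(\tH_i,\bar\psi_i,\bar\gamma_i)$ is \emph{valid} at the current point if
\[
\tH_i\approx_\eta H_i,\qquad \|\bar\psi_i-\psi_i\|^*_{H_i}\le\alpha,\qquad |\bar\gamma_i-\gamma_i|\le\alpha.
\]
\end{definition}

Given such data, define
\[
\bar Z:=\Big(\sum_i n_ie^{2\lambda\bar\gamma_i}\Big)^{1/2},\qquad
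a_i:=\frac{\alpha e^{\lambda\bar\gamma_i}}{\bar Z},\qquad
h_i:=\begin{cases}-a_i\bar\psi_i/\bar\gamma_i&\text{if }\bar\gamma_i\ge\eta/2,\\ 0&\text{otherwise.}\end{cases}
\]
For a reference value $\mu_0$, the search direction solves
\begin{equation}\label{eq:newton}
A\Delta x=0,\qquad A^\top\Delta y+\Delta s=0,\qquad u_i+\tH_i\Delta x_i=h_i,\quad\text{where } u_i:=\frac{\Delta s_i}{\mu_0n_i}.
\end{equation}
With the block-diagonal \emph{scaling matrix} $D:=\operatorname{diag}(\tH_i^{-1}/n_i)$ and $p_i:=\tH_i^{-1}h_i$, this reads
\begin{equation}\label{eq:normal}
(ADA^\top)\Delta y=-\mu_0Ap,\qquad \Delta s=-A^\top\Delta y,\qquad \Delta x=p-D\Delta s/\mu_0.
\end{equation}
Note that $p=(\alpha/\bar Z)\,\bar p$, where $\bar p_i$ depends only on the delayed data of block $i$.

\begin{lem}[One step]\label{lem:step}
Suppose that the current point is centered, the delayed data are valid, and $\mu^+:=\mu/(1+\delta)$ satisfies $1\le\mu_0/\mu^+\le1+\eta$. Then $(x+\Delta x,y+\Delta y,s+\Delta s,\mu^+)$ is centered. Moreover, $\|h_i\|^*_{H_i}\le1.01a_i$, and $r_i:=\|\Delta x_i\|_{H_i}+\|u_i\|^*_{H_i}$ satisfies $\|r\|_w\le2\alpha$.
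\end{lem}

\section{Stability of the Scaling Matrix}\label{sec:stable}

We now choose valid data that change as little as possible.

\subsection{The Delay Rule}

The method runs in \emph{epochs} of $T=2^J$ steps, where $J\ge1$ and $\sqrt\nu\le T\le2\sqrt\nu$. Let $\mu_0$ be the value of $\mu$ at the start of the epoch, and put $\theta:=\alpha/(6J)$. Superscripts denote times within the epoch. The \emph{level} of a time $k\ge1$ is the largest $j$ such that $2^j$ divides $k$, and its \emph{parent} is $k':=k-2^j$. Its \emph{depth} $q(k)$ is the number of ones in its binary expansion, so $q(k)=q(k')+1\le J$.

\begin{definition}[Active block]\label{def:active}
Block $i$ is \emph{active} at time $k\ge1$ if one of the following holds:
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item it was active at some time strictly between $k'$ and $k$;
\item $2^j\delta\sqrt{\nu_i}\ge\theta$;
\item $\sum_{t=k'}^{k-1}a_i^{(t)}\ge\theta$;
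\item $\sum_{t=k'}^{k-1}u_i^{(t)}$ has dual norm at least $\theta$ with respect to $\tH_i^{(k')}$.
\end{enumerate}
\end{definition}

On a semidefinite block we use $\tH_i=\nabla^2\phi_i(\tX_i)$ for a delayed matrix $\tX_i$. When the block is active, we repair only the eigenvalues that have drifted. Write $\tX':=\tX_i^{(k')}$ and diagonalize $\tX'^{-1/2}X_i^{(k)}\tX'^{-1/2}=\sum_le^{\xi_l}z_lz_l^\top$. Then set
\begin{equation}\label{eq:repair}
\tX_i^{(k)}:=\tX'+\sum_{l:\ |\xi_l|>2.5\,\theta q(k)}(e^{\xi_l}-1)\,v_lv_l^\top,\qquad v_l:=\tX'^{1/2}z_l.
\end{equation}

\begin{algorithm}[h]
\textbf{input} a centered point $(x,y,s,\mu_0)$\\
\textbf{set} $(\tH_i,\bar\psi_i,\bar\gamma_i)=(H_i,\psi_i,\gamma_i)$ for all $i$, and $\tX_i=X_i$ on semidefinite blocks\\
\For{$k=0,1,\dots,T-1$}{
\For{\textup{each block $i$ that is active at time $k$}}{
\textbf{refresh} $\bar\psi_i=\psi_i$ and $\bar\gamma_i=\gamma_i$\\
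\textbf{repair} $\tX_i$ by \eqref{eq:repair} if the block is semidefinite, and otherwise set $\tH_i=H_i$
}
\textbf{solve} \eqref{eq:normal}, take the full step, and divide $\mu$ by $1+\delta$
}
\caption{One epoch of the weighted IPM with delayed scaling}\label{alg}
\end{algorithm}

\begin{lem}[Correctness]\label{lem:valid}
In \textbf{Algorithm \ref{alg}}, the delayed data are always valid and all iterates are centered. An $\varepsilon$-solution is found after $O(\log N\log(N/\varepsilon))$ epochs.
\end{lem}

\subsection{How Much the Scaling Matrix Changes}

For an active semidefinite block, let $\rho_i$ be the larger of $1$ and the number of terms in the sum in \eqref{eq:repair}. For other active blocks let $\rho_i=1$. Define
\[
\kappa_k:=\sum_{i\text{ active at }k}n_i\rho_i,\qquad
\Gamma_k:=\sum_{i\text{ active at }k}n_i^2\sqrt{\rho_i}.
\]

\begin{thm}[Stability]\label{thm:stable}
Let $k$ have level $j$. Then $D^{(k)}-D^{(k')}=UW^\top$, where $U$ and $W$ have $O(\kappa_k)$ columns, and multiplying a vector by $U^\top$ or $W^\top$ takes $O(\Gamma_k)$ operations. The vectors $\bar p^{(k)}$ and $\bar p^{(k-1)}$ differ in $O(\Gamma_k)$ coordinates. Moreover,
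\[
\kappa_k=O(\min\{N,\,4^j\log^2N\}),\qquad
\Gamma_k=\Ot\big(2^j\sqrt{Nn}\big),\qquad
\sum_{k=1}^{T-1}\Gamma_k=\Ot\big(N\sqrt n\big).
\]
\end{thm}

The bound on $\kappa_k$ does not depend on the block sizes. The bound on $\sum_k\Gamma_k$ says that applying all the changes of an epoch to a matrix with $N$ columns costs as much as reading it $\Ot(\sqrt n)$ times. Since $n\le\sqrt{2N}$, this is $\Ot(N^{1/4})$ passes, although the epoch has $\Theta(\sqrt N)$ steps.

\section{Solving the Normal Equations}\label{sec:solve}

We give two implementations of \textbf{Algorithm \ref{alg}}. Both solve \eqref{eq:normal} exactly.

\subsection{Many Constraints}

The first stores the matrix $A^\top(ADA^\top)^{-1}A$ and brings it up to date once every $N^{1/4}$ steps. In between, the pending corrections have rank $\Ot(\sqrt N)$ and are applied through the Woodbury identity.

\begin{thm}\label{thm:square}
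Under \ref{A1} and \ref{A2}, a deterministic algorithm finds an $\varepsilon$-solution of (P) in
\[
N^{\max\{\omega,\ \omega(1/2)+1/4\}+o(1)}\log(1/\varepsilon)
\]
operations, whatever the number and sizes of the blocks. By \cite{openai,uzn}, this is at most $N^{9/4+o(1)}\log(1/\varepsilon)$.
\end{thm}

The match with matrix multiplication does not depend on those two recent preprints. The earlier bounds $\omega<2.372$ and $\omega(1/2)<2.05$ \cite{vxxz} also make the first term of the maximum the larger one.

For example, take an SDP of order $n$ with $O(n^2)$ arbitrary linear equations and inequalities. This class includes doubly nonnegative programs, and regression with both a nuclear norm and an $\ell_1$ penalty. Here $N=\Theta(n^2)$, so the cost is $n^{4.5+o(1)}\log(1/\varepsilon)$. This is the bound that \cite{hjstz} gives when there are no inequalities. One dense product per iteration of the standard method would already cost $n^5$.

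\subsection{Few Constraints}

When $m\ll N$, we store only the $m\times m$ normal matrix and its inverse. The iterate is kept implicitly, and the active blocks are found by sketching.

\begin{thm}\label{thm:tall}
Under \ref{A1} and \ref{A2}, a randomized algorithm finds an $\varepsilon$-solution of (P) in an expected number of operations
\[
\Ot\Big(\big(N\sqrt n\,(m+n)+\sqrt N\,m^2+Nm^{\omega-1+o(1)}\big)\log(1/\varepsilon)\Big).
\]
\end{thm}

If $n\le\sqrt m$ and $N\ge m^{3/2}$, this is $\Ot(Nm^{5/4+o(1)})$ per bit, the cost of forming one normal matrix by square multiplications. The term $Nm\sqrt n$ is the analogue of $\sqrt n\,mn^2$ in \cite{jklps}, with the order of the largest block in place of the total order.

\section{Conclusions}

With suitable weights, the primal scaling matrix of any product of semidefinite cones is as stable as that of an LP, along the whole path and without nondegeneracy. This brings the standard conic model to the current matrix multiplication time. The result has limits. It does not improve the known bounds for a single block, and it does not exploit sparse or low-rank data. Its exponent would stay at $9/4$ even if $\omega$ were smaller. We count exact arithmetic operations and make no claim about bit complexity or practical speed.

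\newpage
\appendix
\part*{Appendix}

\paragraph{Structure of the appendix.}
\textbf{Appendix \ref{app:a}} analyzes one step and the initialization, \textbf{Appendix \ref{app:b}} the delay rule, and \textbf{Appendix \ref{app:c}} the two implementations.

\section{Proof of Results in Section \ref{sec:ipm}}\label{app:a}

\subsection{Auxiliary Results}

\begin{lem}[{\cite[Chapter 2]{nn}}]\label{lem:sc}
Let $\phi$ be a logarithmically homogeneous self-concordant barrier with parameter $\vartheta$ for a proper cone $\mathcal C$. Let $x\in\operatorname{int}\mathcal C$ and $H=\nabla^2\phi(x)$.
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item If $t:=\|z\|_H<1$, then $x+z\in\operatorname{int}\mathcal C$,
\[
(1-t)^2H\preceq\nabla^2\phi(x+z)\preceq(1-t)^{-2}H,\qquad
\|\nabla\phi(x+z)-\nabla\phi(x)-Hz\|_H^*\le\tfrac{t^2}{1-t}.
\]
\item $\|x\|_H=\|\nabla\phi(x)\|_H^*=\sqrt\vartheta$ and $-\ip{\nabla\phi(x)}{x}=\vartheta$.
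\item $\|z\|_H\le-\ip{\nabla\phi(x)}{z}$ for all $z\in\mathcal C$.
\end{enumerate}
\end{lem}

\begin{lem}[{\cite[Chapter 6]{bhatia}}]\label{lem:metric}
The function $\operatorname{dist}(X,Y):=\|\log(X^{-1/2}YX^{-1/2})\|_F$ is a metric on the positive definite matrices.
\end{lem}

We also use $\sum_in_i\le N$ and $\sum_in_i^2\le2N$. The second gives $\sum_in_i^3\le2Nn=O(N^{3/2})$.

\subsection{Proof of Lemma \ref{lem:init}}

First consider any centered point. For $z\in\K_i$, \textbf{Lemma \ref{lem:sc}}(c) gives $\ip{\psi_i-\nabla\phi_i(x_i)}{z}\ge(1-\gamma_i)\|z\|_{H_i}\ge0$. Hence $s\in\K^*$. By part (b), the duality gap satisfies
\begin{equation}\label{eq:gap}
\ip{x}{s}\le\mu\sum_in_i(\nu_i+\gamma_i\sqrt{\nu_i})\le2\mu\nu.
\end{equation}

We use the usual big-$M$ construction, as in \cite{cls,lsz}. In the rest of this proof, $\nu$ is the parameter of the original cone. Put $\Omega:=200(\nu+3)\bar cR/\varepsilon$ and consider
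\[
\min\ \ip{c}{x}+\Omega\tau\quad\text{s.t.}\quad Ax+\tau(b-RAe)=b,\quad \ip{g}{x}/R+\sigma=\nu+1,\quad x\in\K,\quad \tau,\sigma\ge0.
\]
Its constraint matrix has full row rank. Since $\ip{g}{e}=\nu$, the point $x=Re$, $\tau=\sigma=1$ is feasible. The multipliers $(0,-\Omega)$ give the slack $c+\Omega g/R$ for $x$, and the slack $\Omega$ for both $\tau$ and $\sigma$.

Take $\mu=\Omega$. The two new blocks have zero error. By homogeneity, the others have $\psi_i=c_i/(\Omega n_i)$ and $\gamma_i\le\bar cR/\Omega\le\eta/2$. Thus $\Phi\le N\sqrt\Lambda\le\Lambda$, with $N$ and $\Lambda$ taken for the enlarged program.

Now take a centered point with $2\mu(\nu+2)\le\varepsilon\bar cR$. This requires a decrease of $\mu$ by a factor $O(N^2/\varepsilon^2)$. The point $x^\star$ extends to a feasible point with $\tau=0$, so \eqref{eq:gap} gives
\[
\ip{c}{x}+\Omega\tau\le\ip{c}{x^\star}+\varepsilon\bar cR.
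\]
By \textbf{Lemma \ref{lem:sc}}(c), $|\ip{c}{z}|\le\bar c\ip{g}{z}$ on $\K$. Hence $\Omega\tau\le(\nu+3)\bar cR$, so $\tau\le\varepsilon$, and $x$ is an $\varepsilon$-solution. \qed

\subsection{Proof of Lemma \ref{lem:step}}

Unmarked norms on block $i$ are taken with respect to $H_i$. Let $\mathcal I:=\{i:\bar\gamma_i\ge\eta/2\}$, and note that $\|a\|_w=\alpha$.

\emph{The intended correction.} For $i\in\mathcal I$ we have $2\alpha/\bar\gamma_i\le4/\lambda\le0.01$ and $a_i\le\bar\gamma_i$. Therefore $\|h_i\|^*\le a_i(\bar\gamma_i+2\alpha)/\bar\gamma_i\le1.01a_i$. Writing
\[
\psi_i+h_i=(1-a_i/\bar\gamma_i)\psi_i+(a_i/\bar\gamma_i)(\psi_i-\bar\psi_i),
\]
we also get
\begin{equation}\label{eq:intended}
\|\psi_i+h_i\|^*\le\gamma_i-a_i(\gamma_i-\alpha)/\bar\gamma_i\le\gamma_i-0.99a_i.
\end{equation}

\emph{The step size.} By \eqref{eq:newton}, $\sum_in_i\ip{u_i}{\Delta x_i}=\ip{\Delta s}{\Delta x}/\mu_0=0$. Hence
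\[
\sum_in_i\Big(\|\Delta x_i\|_{\tH_i}^2+(\|u_i\|^*_{\tH_i})^2\Big)=\sum_in_i(\|h_i\|^*_{\tH_i})^2\le e^\eta(1.01\alpha)^2.
\]
It follows that $\|r\|_w^2\le2e^{2\eta}(1.01\alpha)^2\le4\alpha^2$. In particular $r_i\le2\alpha$, so $x+\Delta x$ is interior. The linear equations are preserved by \eqref{eq:newton}.

\emph{The new error.} Let $\chi_i:=\nabla\phi_i(x_i+\Delta x_i)-\nabla\phi_i(x_i)-H_i\Delta x_i$. Then
\[
\psi_i^+-\psi_i-h_i=\delta\big(\psi_i-\nabla\phi_i(x_i)\big)+\Big(\frac{\mu_0}{\mu^+}-1\Big)u_i+(H_i-\tH_i)\Delta x_i+\chi_i.
\]
The four terms have dual norms at most $2\delta\sqrt{\nu_i}$, $\eta\|u_i\|^*$, $1.01\eta\|\Delta x_i\|$ and $3\alpha\|\Delta x_i\|$. Their sum is at most $2\delta\sqrt{\nu_i}+2\eta r_i$. Since $\delta\sqrt{\nu_i}\le\eta\alpha$, this gives $\|\psi_i^+\|^*\le1.5\eta$. Passing to the norm at the new point multiplies this by at most $(1-r_i)^{-1}$, which adds at most $2\eta r_i$. With \eqref{eq:intended},
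\[
\gamma_i^+\le\gamma_i+\zeta_i,\qquad \zeta_i:=-0.99a_i\mathbf 1_{i\in\mathcal I}+\beta_i,\qquad \beta_i:=4\eta r_i+2\delta\sqrt{\nu_i}.
\]
Here $\|\beta\|_w\le10\eta\alpha=0.1\alpha$. So $\|\zeta\|_w\le1.1\alpha$ and $\lambda|\zeta_i|\le0.011$.

\emph{The potential.} If $\Phi<\Lambda/2$, then $\Phi^+\le e^{0.011}\Phi<\Lambda$. Otherwise let $Z^2:=\sum_in_ie^{2\lambda\gamma_i}$. By Cauchy--Schwarz, $Z^2\ge\Phi^2/N\ge4N\Lambda$. For $i\notin\mathcal I$ we have $\gamma_i\le\eta/2+\alpha$, and so $e^{2\lambda\gamma_i}\le2\Lambda$. Thus the blocks in $\mathcal I$ carry at least half of $Z^2$.

Validity gives $a_i\ge e^{-2\eta}\alpha e^{\lambda\gamma_i}/Z$. Using $e^{\lambda\zeta_i}\le1+\lambda\zeta_i+0.011\lambda|\zeta_i|$ and Cauchy--Schwarz,
\[
\frac{\Phi^+-\Phi}{\lambda}\le-0.99e^{-2\eta}\frac{\alpha Z}{2}+Z\|\beta\|_w+0.011Z\|\zeta\|_w\le(-0.48+0.12)\,\alpha Z<0.
\]
In both cases $\Phi^+\le\Lambda$. \qed

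\section{Proof of Results in Section \ref{sec:stable}}\label{app:b}

\subsection{Proof of Lemma \ref{lem:valid}}

Within an epoch, $1\le\mu_0/\mu\le(1+\delta)^T\le e^{2\eta\alpha}\le1+\eta$, as \textbf{Lemma \ref{lem:step}} requires. We prove by induction on $k$ that iterate $k$ is centered and that, with $q=q(k)$,
\begin{equation}\label{eq:inv}
\tH_i\approx_{5\theta q}H_i,\qquad \tX_i\approx_{2.5\theta q}X_i,\qquad \|\bar\psi_i-\psi_i\|^*_{H_i}\le6\theta q,\qquad |\bar\gamma_i-\gamma_i|\le6\theta q.
\end{equation}
The second relation concerns semidefinite blocks, where it implies the first. Since $6\theta q\le\alpha$, \eqref{eq:inv} implies validity, and \textbf{Lemma \ref{lem:step}} then shows that iterate $k+1$ is centered.

At time $0$ all errors vanish. For an active block, \eqref{eq:inv} holds by construction. Indeed, \eqref{eq:repair} sets the selected eigenvalues of $\tX_i^{-1}X_i$ to $1$ and leaves the others equal to $e^{\xi_l}$.

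Let block $i$ be inactive at time $k$, and drop the index $i$ from its vectors. By test (i), its data have not changed since time $k'$. Summing \eqref{eq:newton},
\[
x^{(k)}-x^{(k')}=\tH^{-1}\sum_{t=k'}^{k-1}\big(h^{(t)}-u^{(t)}\big).
\]
We have $\|h^{(t)}\|^*_{\tH}\le1.02a_i^{(t)}$, and tests (iii) and (iv) fail. So this vector has norm at most $2.02\theta$ with respect to $\tH$, and at most $2.1\theta$ with respect to $H^{(k')}$. Consequently $H^{(k)}\approx_{5\theta}H^{(k')}$, and $X^{(k)}\approx_{2.5\theta}X^{(k')}$ on a semidefinite block. The dual norms at the two times agree within a factor $1+3\theta$. This proves the first two relations in \eqref{eq:inv}.

Next, $\psi^{(k)}-\psi^{(k')}$ equals
\[
\frac{\mu_0}{\mu^{(k)}}\sum_{t=k'}^{k-1}u^{(t)}
+\big((1+\delta)^{2^j}-1\big)\big(\psi^{(k')}-\nabla\phi_i(x^{(k')})\big)
+\big(\nabla\phi_i(x^{(k)})-\nabla\phi_i(x^{(k')})\big).
\]
In the dual norm at time $k'$, the three terms are at most $1.1\theta$, $1.1\theta$ and $2.2\theta$. These bounds follow from the failure of test (iv), the failure of test (ii), and \textbf{Lemma \ref{lem:sc}}(a), respectively. Their sum is below $5\theta$. Hence at time $k$,
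\[
\|\bar\psi-\psi^{(k)}\|^*\le(1+3\theta)\big(6\theta(q-1)+5\theta\big)\le6\theta q,\qquad
|\gamma^{(k)}-\gamma^{(k')}|\le5\theta+3\theta(\eta+5\theta)\le6\theta.
\]
This completes the induction.

Each epoch divides $\mu$ by at least $e^{\eta\alpha/2}$, and $\alpha=\Theta(1/\log N)$. The number of epochs follows from \textbf{Lemma \ref{lem:init}}. \qed

\subsection{Proof of Theorem \ref{thm:stable}}

\emph{Movement.} Measure the movement of block $i$ between $k'$ and $k$ by
\[
\ell_i:=\sum_{t=k'}^{k-1}\big(r_i^{(t)}+a_i^{(t)}+\delta\sqrt{\nu_i}\big).
\]
By \textbf{Lemma \ref{lem:step}} and the triangle inequality,
\begin{equation}\label{eq:ell}
\|\ell\|_w\le4\alpha\,2^j.
\end{equation}
Every active block has $\ell_i\ge\theta/2$. For test (i) this follows by induction on $k$, because every time in $(k',k)$ has its parent in $[k',k)$. For tests (ii) and (iii) it is immediate. If (i) fails, then $\tH_i^{(k')}$ is valid at all times in $[k',k)$, which handles test (iv).

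\emph{Rank.} On a semidefinite block, $\operatorname{dist}(X_i^{(t)},X_i^{(t+1)})\le2r_i^{(t)}$. By \textbf{Lemma \ref{lem:metric}}, $\operatorname{dist}(X_i^{(k')},X_i^{(k)})\le2\ell_i$. So at most $(\ell_i/\theta)^2$ eigenvalues of $(X_i^{(k')})^{-1}X_i^{(k)}$ have a logarithm larger than $2.5\theta$ in absolute value.

By \eqref{eq:inv} at time $k'$ and the Courant--Fischer theorem, replacing $X_i^{(k')}$ with $\tX_i^{(k')}$ moves each ordered logarithm by at most $2.5\theta(q(k)-1)$. The sum in \eqref{eq:repair} therefore has at most $(\ell_i/\theta)^2$ terms. Hence $\rho_i\le4\ell_i^2/\theta^2$ for every active block, and \eqref{eq:ell} gives
\[
\kappa_k\le\frac{4\|\ell\|_w^2}{\theta^2}=O(4^jJ^2).
\]
Also $\kappa_k\le2N$, since $\rho_i\le n_i$.

\emph{Work.} By Cauchy--Schwarz,
\begin{equation}\label{eq:cs}
\Gamma_k=\sum_{i\text{ active}}n_i^{3/2}\sqrt{n_i\rho_i}\le\Big(\sum_in_i^3\Big)^{1/2}\sqrt{\kappa_k}=\Ot\big(2^j\sqrt{Nn}\big).
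\end{equation}
At most $T/2^j$ times have level $j$. Summing over the $J$ levels gives $\sum_k\Gamma_k=\Ot(T\sqrt{Nn})=\Ot(N\sqrt n)$.

\emph{The factors.} Inactive blocks contribute nothing to $D^{(k)}-D^{(k')}$ or to $\bar p^{(k)}-\bar p^{(k-1)}$. The active blocks have total dimension $O(\Gamma_k)$. On an active block of constant dimension, take $U_i=I$ and let $W_i^\top$ be the change in $D_i$.

On an active semidefinite block, $D_i(Y)=\tX_iY\tX_i/n_i$. Write \eqref{eq:repair} as $\tX-\tX'=VGV^\top$, where $V$ has at most $\rho_i$ columns and $G$ is diagonal. Define
\[
U_i(Q):=\tfrac12(QV^\top+VQ^\top),\qquad W_i^\top(Y):=\tfrac1{n_i}(\tX+\tX')YVG.
\]
Then $U_i^\top(Y)=YV$. Moreover, $n_iU_iW_i^\top(Y)$ is the symmetric part of $(\tX+\tX')Y(\tX-\tX')$, which is $\tX Y\tX-\tX'Y\tX'$. This is the required factorization, with at most $n_i\rho_i$ columns.

Applying $U_i^\top$ or $W_i^\top$ takes at most two products of an $n_i\times n_i$ matrix with an $n_i\times\rho_i$ matrix. Splitting into square blocks of order $\rho_i$ and using $\omega<5/2$, each product costs $O(n_i^2\sqrt{\rho_i})$. \qed

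\section{Proof of Results in Section \ref{sec:solve}}\label{app:c}

By \textbf{Lemma \ref{lem:valid}}, it suffices to bound the cost of one epoch.

\subsection{Proof of Theorem \ref{thm:square}}

We keep $x$ and $s$ explicitly. The tests, the repairs and all other blockwise operations cost $O(N+\sum_in_i^3)=O(N^{3/2})$ per step, or $O(N^2)$ per epoch. The vector $y$ is not needed, and can be recovered from $s$ at the end. It remains to compute
\[
\Delta s=\frac{\mu_0\alpha}{\bar Z}\,M^{(k)}\bar p^{(k)},\qquad M^{(k)}:=A^\top(AD^{(k)}A^\top)^{-1}A.
\]
Suppose $D$ and $\widehat D=D+UW^\top$ are both positive definite, with corresponding matrices $M$ and $\widehat M$. The Woodbury identity gives
\begin{equation}\label{eq:wood}
\widehat M=M-(MU)(I+W^\top MU)^{-1}(W^\top M).
\end{equation}
The middle matrix is invertible, since its determinant is $\det(A\widehat DA^\top)/\det(ADA^\top)$.

Choose $J_0$ with $N^{1/4}\le2^{J_0}<2N^{1/4}$. Call a time \emph{major} if $2^{J_0}$ divides it, and \emph{minor} otherwise.

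\emph{Major times.} At these times we form $M^{(k)}$ and $M^{(k)}\bar p^{(k)}$ explicitly. At time $0$, forming $AD$ costs $O(N\sum_in_i^{5/2})=O(N^2\sqrt n)$, and the rest costs $N^{\omega+o(1)}$.

The parent of a later major time is major, so we can apply \eqref{eq:wood} to the stored matrix $M=M^{(k')}$. By \textbf{Theorem \ref{thm:stable}} and the symmetry of $M$, forming $MU$, $W^\top M$ and $W^\top MU$ costs $O(N\Gamma_k)$. Over the epoch this is $\Ot(N^2\sqrt n)$.

The remaining inversion and products cost $N^{\omega(t)+o(1)}$, where $4^j=N^t$ and $t\in[1/2,1]$ up to $o(1)$. This also covers the product with $\bar p^{(k)}$. There are $O(N^{(1-t)/2})$ times of level $j$. The function $(1-t)/2+\omega(t)$ is convex, so it is largest at an endpoint. All major times of all levels therefore cost
\[
N^{\max\{\omega(1/2)+1/4,\ \omega\}+o(1)}+\Ot(N^2\sqrt n).
\]

\emph{Minor times.} Let $k_0$ be the last major time and $M=M^{(k_0)}$. At a minor time $k$, we compute and store $MU$ for its factor $U$. We also update $M\bar p$ from the previous step, using the columns of $M$ on the active blocks. Both cost $O(N\Gamma_k)$, again $\Ot(N^2\sqrt n)$ over the epoch.

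Following parents from $k$ leads to $k_0$ through at most one time of each level $j<J_0$. Concatenating the factors of these times gives
\[
D^{(k)}=D^{(k_0)}+\mathbf U\mathbf W^\top.
\]
By \textbf{Theorem \ref{thm:stable}}, $\mathbf U$ has $\Ot(4^{J_0})=\Ot(\sqrt N)$ columns. Applying $\mathbf W^\top$ to a vector costs $\Ot(2^{J_0}\sqrt{Nn})=\Ot(N)$. The matrix $M\mathbf U$ is already stored.

Thus we can form $I+\mathbf W^\top M\mathbf U$, solve with it by Gaussian elimination, and obtain $M^{(k)}\bar p$ from \eqref{eq:wood}, all in $\Ot(N^{3/2})$ operations. Over the epoch this is $\Ot(N^2)$.

Finally, $N^2\sqrt n=O(N^{9/4})$ and $\omega(1/2)\ge2$, so every term is within the stated bound. \qed

\subsection{Proof of Theorem \ref{thm:tall}}

We reproduce the run of \textbf{Algorithm \ref{alg}} without visiting every block in every step.

\emph{Implicit iterates.} For all times in the epoch, store $y^{(k)}$ and $\Sigma^{(k)}:=\sum_{t<k}\alpha/\bar Z^{(t)}$. For each block, store the versions of its delayed data, the last time $t_i$ at which they were set, and $x_i^{(t_i)}$. By \eqref{eq:normal},
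\[
s_i^{(k)}=c_i-A_i^\top y^{(k)},\qquad
x_i^{(k)}=x_i^{(t_i)}+\big(\Sigma^{(k)}-\Sigma^{(t_i)}\big)\bar p_i+\frac{D_iA_i^\top\big(y^{(k)}-y^{(t_i)}\big)}{\mu_0}.
\]
Evaluating and repairing a block, and updating $\bar Z$ and $A\bar p$ accordingly, therefore costs $O((m+n)n_i^2)$. By \textbf{Theorem \ref{thm:stable}}, the total over all active blocks and all times is $\Ot((m+n)N\sqrt n)$.

\emph{Normal equations.} At time $0$, forming and inverting $ADA^\top$ costs $O(mN\sqrt n)+Nm^{\omega-1+o(1)}$. At a later time, the normal matrix is that of the parent plus $(AU)(AW)^\top$. Forming these two factors costs $O(m\Gamma_k)$.

If $\kappa_k\le m$, updating the matrix and its inverse by the Woodbury identity costs $O(m^2\sqrt{\kappa_k+1})$, because $\omega<5/2$. If $\kappa_k>m$, we update the matrix and invert it again, at cost $\kappa_km^{\omega-1+o(1)}$. Summing over levels with $\kappa_k=\Ot(4^j)$ gives $\Ot(\sqrt Nm^2+Nm^{\omega-1+o(1)})$. This also covers the $O(m^2)$ operations per step for $\Delta y$.

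\emph{Tests (i)--(iii).} The blocks caught by (i) are those active at one of the times $k-2^l$ with $0\le l<j$. Those caught by (ii) form a prefix of the blocks sorted by decreasing $\nu_i$. For a block not caught by (i), test (iii) reads $e^{\lambda\bar\gamma_i}(\Sigma^{(k)}-\Sigma^{(k')})\ge\theta$, so a search tree keyed by $\bar\gamma_i$ lists these blocks. The cost is $\Ot(1)$ per step and per active block.

\emph{Test (iv).} Put $F_i:=\tH_i^{-1/2}A_i^\top/(\mu_0n_i)$ and $z:=y^{(k)}-y^{(k')}$. For a block not caught by (i), the test reads $\|F_iz\|\ge\theta$, and validity gives $\|F_iz\|\le2\ell_i$.

At the start of the epoch, draw independent matrices $G_i$ with $L=O(\log N)$ rows and independent $\mathcal N(0,1/L)$ entries. Build a balanced binary tree whose leaves are the blocks. At each node, store the $L\times m$ matrix $\sum_iG_iF_i$, summed over the leaves below it. Changing one leaf and its ancestors costs $\Ot((m+n)n_i^2)$, which fits the bound for active blocks above.

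At time $k$, first set to zero the leaves caught by (i). They are restored after their repair. Multiply a node's matrix by $z$, and use the squared norm of the result as an estimate of the node's \emph{mass} $\sum_i\|F_iz\|^2$. Descend from the root through all nodes whose estimate is at least $\theta^2/2$, and test the leaves reached exactly.

Suppose that every estimate is within a factor $2$ of the mass. Then all blocks satisfying (iv) are found, and every node passed through has mass at least $\theta^2/4$. By \eqref{eq:ell}, the total mass is $O(\alpha^24^j)$. So $\Ot(4^j)$ nodes are examined, at cost $\Ot(m)$ each, which is $\Ot(Nm)$ over the epoch.

Every leaf reached has $\ell_i\ge\theta/4$, so $\sum n_i=\Ot(4^j)$ over these leaves. As in \eqref{eq:cs}, their total dimension is $\Ot(2^j\sqrt{Nn})$. The exact tests thus cost $\Ot((m+n)N\sqrt n)$ over the epoch.

\emph{Probability.} \textbf{Algorithm \ref{alg}} is deterministic. The vectors $z$ and matrices $F_i$ of its exact run are therefore independent of the $G_i$. For that run, each estimate is distributed as the mass times $\chi^2_L/L$, and there are $O(NT)$ estimates. For a suitable $L=O(\log N)$, all are within a factor $2$ with probability at least $1/2$. On this event, induction on $k$ shows that the implementation coincides with the exact run.

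We abandon an attempt if it exceeds the time bound or meets a block outside the interior of its cone. At the end of an attempt, we evaluate all blocks and check that the point is centered, in $O((m+n)N)$ operations. After a failure we repeat the epoch with fresh $G_i$. The expected number of attempts is at most two, and the output is always correct. \qed

\end{document}
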